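\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\dd{\,\mathrm d}
\def\E{\mathbf E}
\def\Q{\mathcal Q}
\def\PP{\mathcal P}
\def\ls{\lesssim}
\def\vv{\langle v\rangle}
\def\e{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\step}[2]{\par\smallskip{\it\underline{Step #1}. #2.}}

\begin{document}

\title[Vlasov-Poisson-Landau at the Finite-Energy Threshold]{The Vlasov-Poisson-Landau System with Specular Reflection: the Finite-Energy Threshold and Sharp Decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

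\begin{abstract}
We study the Vlasov-Poisson-Landau system near a Maxwellian in a bounded $C^3$ domain with specular reflection. We prove global existence, uniqueness and stability for measurable perturbations that lie below a radial envelope of small kinetic energy. For the envelope $\vv^{-k}$ this covers all $k>5$, and stability fails for $k\le5$. The distribution relaxes like $t^{-(k-5)/3}$ and the electric field like $t^{-(k-3)/3}$. We compute the leading term of the distribution and, in time mean, that of the field. The latter is governed by the first integrals of the billiard in the domain; its rate is attained, for instance, in a solid torus. For the Gaussian perturbations considered by Dong, Guo and Ouyang, the optimal rate is $\exp\{-(\pi(9/5)^{1/3}+o(1))t^{2/3}\}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Set-up}

\subsection{The Vlasov-Poisson-Landau System}
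This paper addresses two questions about a collisional plasma in a container: how heavy a velocity tail the equilibrium can tolerate, and how fast the plasma and its field relax. We use the one-species model and the normalization of Dong, Guo and Ouyang \cite{DGO}:
\begin{equation}\label{VPL}
\partial_tF+v\cdot\nabla_xF+\E\cdot\nabla_vF=\Q[F,F],\qquad F(0)=F_0,\qquad (x,v)\in\Omega\times\R^3 .
\end{equation}
From now on $\nabla=\nabla_v$ and $Y=\partial_t+v\cdot\nabla_x$. With the Coulomb kernel $\Phi(v)=|v|^{-1}(I-|v|^{-2}v\otimes v)$, put
\[
a[G]=\Phi*G,\qquad b[G]=\nabla\cdot a[G]=-2\frac{v}{|v|^3}*G,\qquad \rho[G]=\int G\dd v .
\]
Then $\nabla\cdot b[G]=-8\pi G$, and the Landau operator is
\[
\Q[G,F]=\nabla\cdot\big(a[G]\nabla F-b[G]F\big)=a[G]:\nabla^2F+8\pi GF .
\]

\subsubsection{Maxwellian and Electric Field}
Let $\mu=e^{-|v|^2}$, $\rho_0=\pi^{3/2}$ and $\sigma=a[\mu]$. Our perturbation is $f=F-\mu$; the unknown of \cite{DGO} is $\mu^{-1/2}f$. For a function $g$ with $\iint g=0$, let $\E_g=-\nabla_x\phi_g$, where $-\Delta_x\phi_g=\rho[g]$. Throughout, we impose either $\phi_g=0$ on $\partial\Omega$, or $\partial_n\phi_g=0$ on $\partial\Omega$ and $\int\phi_g=0$. In \eqref{VPL}, $\E=\E_f$, and we write $\phi=\phi_f$.

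\subsubsection{Domain and Boundary Condition}
The domain $\Omega\subset\R^3$ is bounded, connected and $C^3$, with outward normal $n_x$. Particles are reflected specularly:
\begin{equation}\label{spec}
F(t,x,v)=F(t,x,\mathcal R_xv),\qquad \mathcal R_xv=v-2(n_x\cdot v)n_x,\qquad x\in\partial\Omega .
\end{equation}

\subsubsection{Conservation Laws}
Let $\mathcal K$ be the space of rigid fields $U(x)=c_1+c_2\times x$ tangent to $\partial\Omega$. It is trivial unless $\Omega$ has a rotational symmetry. As in \cite{DGO}, we fix the mass and the angular momentum. We call $F_0$ \emph{normalized} if
\[
F_0\ge0,\qquad \iint(F_0-\mu)=0,\qquad \iint (U\cdot v)F_0=0\quad(U\in\mathcal K).
\]
The total energy is $\mathcal E=\iint|v|^2F_0+\int|\E(0)|^2$. We denote by $\mu_e$ the centered Maxwellian with density $\rho_0$ and $\iint|v|^2\mu_e=e$, and we put $\mathcal E_\mu=\iint|v|^2\mu$.

\subsection{Modulation and Reformulation}
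For small $\alpha=(\beta,U)\in\R\times\mathcal K$, let
\[
M_\alpha=(1+\beta)^{3/2}\exp\{-(1+\beta)|v-U(x)|^2\}.
\]
This function has density $\rho_0$, satisfies \eqref{spec}, and $\Q[M_\alpha,M_\alpha]=0$. The tangent space of the family at $\mu$ is
\[
\mathcal N=\big\{\big(c(|v|^2-\tfrac32)+U\cdot v\big)\mu:\ c\in\R,\ U\in\mathcal K\big\}.
\]
No nonzero $g\in\mathcal N$ satisfies
\begin{equation}\label{orth}
\iint g\mu=0,\qquad \iint g\,(U'\cdot v)\mu=0\quad(U'\in\mathcal K).
\end{equation}
By the inverse function theorem, if $\|f\|_\infty$ is small there is a unique small $\alpha(t)$ for which
\[
g:=F-M_{\alpha}
\]
satisfies \eqref{orth}. It is a smooth function of the corresponding moments of $F$, and $|\alpha|\ls\|f\|_\infty$. Note that $\E=\E_g$. In terms of the operator $\PP_G=Y+\E_{G-\mu}\cdot\nabla-\Q[G,\cdot\,]$, equation \eqref{VPL} becomes
\begin{equation}\label{geq}
\PP_Fg=\Q[g,M_\alpha]-\E_g\cdot\nabla M_\alpha-\dot\alpha\cdot\partial_\alpha M_\alpha+(1+\beta)M_\alpha\,v\cdot\nabla_x|U|^2 .
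\end{equation}

\subsection{Definition and Notation}
\subsubsection{Norms}
We write $r=|v|$, $\omega=v/r$, $\vv=(1+r^2)^{1/2}$ and $|\xi|_A^2=A\xi\cdot\xi$. Suprema are essential suprema, and
\[
\|g\|_{\infty,k}=\sup\vv^k|g|,\qquad \|g\|_*=\|g\|_\infty+\sup_x\int|g|\dd v,\qquad [g]=\|g\|_{\infty,5}+\sup_x\int\vv^2|g|\dd v .
\]

\subsubsection{Solutions}
A \emph{test function} is a Lipschitz function on $[0,T]\times\overline\Omega\times\R^3$ that satisfies \eqref{spec} and vanishes for $t=T$ and for large $r$. By $L^2_{\rm loc}$ we mean square integrability on each set $(0,T)\times\Omega\times B_L$. For $h,\nabla h,H,S\in L^2_{\rm loc}$, the equation
\begin{equation}\label{weak}
Yh=\nabla\cdot H+S,\qquad h(0)=h_0,
\end{equation}
means that $\iiint(-hY\varphi+H\cdot\nabla\varphi-S\varphi)=\iint h_0\varphi(0)$ for all test functions $\varphi$. Thus \eqref{spec} is part of every equation posed in $\Omega$. We read $a:\nabla^2h$ as $\nabla\cdot(a\nabla h)-b\cdot\nabla h$.

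A \emph{solution} on $[0,T]$ is a function $F\ge0$ that satisfies \eqref{VPL} in this sense, with $\iint f(t)=0$ and $\sup_t\|F(t)\|_{\infty,4}<\infty$. The solutions of \cite{DGO} are of this kind.

\subsubsection{Profiles}
Fix $K\ge6$. A \emph{$K$-profile} is a positive function $m\in C^2([1,\infty))$ such that
\[
5m\le-zm'\le Km,\qquad z^2|m''|\le K(K+1)m .
\]
Examples are $z^{-k}$ with $5\le k\le K$ and, for $K$ large, $z^{-5}(1+\log z)^{-j}$ with $j\ge0$. When $m$ appears as a function of $v$, it means $m(\vv)$. We set
\begin{gather*}
\|m\|=\int_1^\infty z^4m\dd z,\qquad R=R(t)=(1+t)^{1/3},\qquad Z=(1+t+r^3)^{1/3},\\
\theta(t)=R^3m(R),\qquad \Theta(t)=\int_R^\infty z^4m\dd z .
\end{gather*}
Up to constants, $\theta$ and $\Theta$ are the mass and the energy of $m$ beyond the speed $R$. Unless stated otherwise, implicit constants depend only on $K$ and $\Omega$.

\section{Main Results and Ideas}

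\subsection{Background and Motivation}
Guo proved the stability of the Maxwellian in a periodic box for the Landau equation \cite{G02} and for the Vlasov-Poisson-Landau system \cite{G12}. Guo, Hwang, Jang and Ouyang \cite{GHJO} introduced a mirror extension to treat the Landau equation with specular walls. Dong, Guo and Ouyang \cite{DGO} added the field. They assume that $\mu^{-1/2}f_0$, its first $x$-derivatives and its first two $v$-derivatives are small in $\|\cdot\|_{\infty,\vartheta_0}$ with $\vartheta_0$ large. They obtain a unique global solution that decays algebraically, at the cost of velocity weights.

Cao, Deng and Li \cite{CDL} allow polynomial tails together with a field, for weighted $H^2$ data in a torus or a union of cubes. The closest result in general domains is that of Carrapatoso and Mischler \cite{CM}, for the Landau equation without a field and with Maxwell walls. In the Coulomb case, for $\|f_0\|_{\infty,k}$ small and $k>k_0>5$, they construct solutions that decay like $(\log t/t)^{(k-k_0)/3}$; they do not prove uniqueness. Recent uniqueness results without a field concern $C^5$ data with in-flow or diffuse walls \cite{OW}, and uniformly continuous solutions \cite{W}.

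As for rates, Strain and Guo \cite{SG} proved a bound $e^{-ct^{2/3}}$, with some $c>0$, for the periodic Landau equation. Bobylev, Gamba and Zhang \cite{BGZ} studied this law heuristically and numerically for linear radial models. Carlen, Carvalho and Lu \cite{CCL} showed that the initial tail limits the rate for the homogeneous Boltzmann equation with soft potentials.

A field makes heavy tails harder to handle. The friction on a particle of speed $r$ is only $2\rho_0r^{-2}$, so at time $t$ the surviving tail has speeds $r\gtrsim t^{1/3}$. A field much larger than $t^{-2/3}$ could overcome the friction at all these speeds. Near the finite-energy threshold, however, $f$ decays arbitrarily slowly. One must therefore show that the field decays much faster than $f$.

\subsection{Statement of the Main Theorem}

\begin{theorem}[Main Theorem]\label{main}
There is $\e_0=\e_0(K,\Omega)>0$ with the following property. Let $m$ be a $K$-profile and let $F_0$ be measurable and normalized, with
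\[
|F_0-\mu|\le m(\vv),\qquad \|m\|\le\e_0 .
\]
\begin{itemize}
\item {\rm(Existence \& Uniqueness).} There is exactly one global solution $F$. It is locally H\"older continuous on $(0,\infty)\times\overline\Omega\times\R^3$, and it conserves mass, energy and angular momentum.
\item {\rm(Stability without loss of weight).} For all $t\ge0$,
\begin{equation}\label{stab}
|F-\mu|\ls m(\vv)+\|m\|\mu^{1/2}.
\end{equation}
\item {\rm(Pointwise decay).} For all $t\ge0$,
\begin{equation}\label{decay}
|F-\mu_{\mathcal E}|\ls m(Z)+\Theta(t)\vv^{-6},\qquad \|\E(t)\|_\infty\ls\theta(t).
\end{equation}
\item {\rm(Leading term).} Let $\mathcal T(t)=\iint(|v|^3-6\rho_0t)_+^{2/3}F_0$. As $t\to\infty$,
\begin{equation}\label{lead}
\|F(t)-\mu_{\mathcal E-\mathcal T(t)}\|_*=o\big(R^5m(R)\big)=o(\Theta(t)).
\end{equation}
If $F_0\ge cm$ for large $|v|$, with $c>0$, then $\|F(t)-\mu_{\mathcal E}\|_\infty\simeq\Theta(t)$ for large $t$, with constants depending also on $c$.
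\end{itemize}
\end{theorem}

For $m=\e z^{-k}$ with $k>5$ we have $\Theta\simeq\e(1+t)^{-(k-5)/3}$ and $\theta=\e(1+t)^{-(k-3)/3}$. The condition on the envelope cannot be relaxed.

\begin{corollary}[Threshold]\label{thresh}
Let $m$ be a profile with $\|m\|=\infty$. There is $\eta>0$ such that, for every $\e>0$, some normalized $F_0$ of finite energy with $|F_0-\mu|\le\e m$ generates a global solution with $\lim_{t\to\infty}\|F(t)-\mu\|_\infty\ge\eta$. In particular, among normalized data, $\mu$ is Lyapunov stable in $\|\cdot\|_{\infty,k}$ if and only if $k>5$.
\end{corollary}

The leading term of the field depends on the shape of $\Omega$. Let $\mathcal V$ be the space of all $\psi\in L^2(\Omega\times\mathbb S^2)$ such that $\nabla_\omega\psi\in L^2$ and
\[
\iint\psi\,\omega\cdot\nabla_x\zeta\dd\omega\dd x=0\quad\text{for all Lipschitz $\zeta(x,\omega)$ satisfying \eqref{spec}}.
\]
These are the first integrals of the billiard that have one angular derivative. Let $\Pi$ be the orthogonal projection onto the $L^2$ closure $\overline{\mathcal V}$. The form $\iint|\nabla_\omega\psi|^2$ is closed on $\mathcal V$, so it defines a self-adjoint operator $\mathcal A\ge0$ on $\overline{\mathcal V}$. Put
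\begin{equation}\label{flat}
F^\flat(t,x,r\omega)=\Big[(r/r_t)^{\mathcal A/2}\,\Pi F_0(\cdot,r_t\,\cdot)\Big](x,\omega),\qquad r_t=(r^3+6\rho_0t)^{1/3}.
\end{equation}
For $\varrho\in L^2(\Omega)$, let $\varphi=\mathcal D\varrho$ solve the Debye screening equation
\[
-\Delta_x\varphi+2\rho_0\Big(\varphi-\fint_\Omega\varphi\Big)=\varrho-\fint_\Omega\varrho
\]
with the same side conditions as $\phi$. Note that $\nabla_x\mathcal D\varrho=0$ exactly when $\varrho$ is constant.

\begin{theorem}[Electric Field]\label{field}
In Theorem \ref{main} let $\mathcal E=\mathcal E_\mu$. Then, as $T\to\infty$,
\begin{equation}\label{Easym}
\fint_T^{2T}\big\|\E(t)+\nabla_x\mathcal D\rho[F^\flat(t)]\big\|_{L^2(\Omega)}\dd t=o(\theta(T)).
\end{equation}
Moreover, the following alternative holds.
\begin{itemize}
\item If $\int\psi\dd\omega$ is constant in $x$ for every $\psi\in\mathcal V$, then $\fint_T^{2T}\|\E\|_{L^2}=o(\theta(T))$ for all such solutions.
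\item Otherwise, for each $k>5$ there are data with $\|f_0\|_{\infty,k}$ arbitrarily small for which $\fint_T^{2T}\|\E\|_{L^2}$ is comparable to $T^{-(k-3)/3}$ as $T\to\infty$. This is the case in every rotationally symmetric domain.
\end{itemize}
\end{theorem}

Finally we return to Gaussian tails. For $0<\kappa<1$ let
\[
I(\kappa)=3\int_0^\kappa p^2(1-p)^2\dd p,\qquad c_\kappa=(6\rho_0)^{2/3}I(\kappa)^{1/3}.
\]
The data of \cite{DGO} correspond to $\kappa=\frac12$, and $c_{1/2}=\pi(9/5)^{1/3}$.

\begin{theorem}[Gaussian Tails]\label{gauss}
Let $F_0$ be normalized, with $\mathcal E=\mathcal E_\mu$.
\begin{enumerate}
\item Let $0\le\vartheta\le\vartheta_0$. If $\e=\|\mu^{-1/2}f_0\|_{\infty,\vartheta_0}$ is small, depending on $\vartheta_0$ and $\Omega$, then
\[
\|\mu^{-1/2}f(t)\|_{\infty,\vartheta}\le C_{\vartheta_0}\e(1+t)^{\vartheta-\vartheta_0}.
\]
This rate is attained if $f_0\ge c\mu^{1/2}\vv^{-\vartheta_0}$ for large $|v|$, with $c>0$.
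\item Let $\|f_0\|_{\infty,10}$ be small and $|f_0|\le\mu^{\kappa+o(1)}$ as $|v|\to\infty$, uniformly in $x$. Then
\[
\|f(t)\|_\infty+\|\E(t)\|_\infty\le\exp\{-(c_\kappa+o(1))t^{2/3}\}.
\]
If $f_0=\mu^{\kappa+o(1)}$ as $|v|\to\infty$, then $\|f(t)\|_\infty=\exp\{-(c_\kappa+o(1))t^{2/3}\}$.
\end{enumerate}
\end{theorem}

\begin{remark}
(1) By uniqueness, these results apply to the solutions of \cite{DGO}. We do not extend the bounds of \cite{DGO} on $\nabla f$ and $\partial_tf$ to rough data.

(2) The energy is not prescribed in Corollary \ref{thresh}. Data of small energy that lie below no small profile are not covered here.

(3) We prove \eqref{Easym} only in time mean. The upper bound \eqref{decay} holds at every time.
\end{remark}

\subsection{Bootstrap Proposition}
Call a solution \emph{$\delta$-small} if $F_0$ is normalized and $|f|\le\tilde m$ at all times, for some $K$-profile $\tilde m$ with $\|\tilde m\|\le\delta$.

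\begin{proposition}[Bootstrap Estimate]\label{boot}
There are $\delta,C_*>0$, depending only on $K$ and $\Omega$, such that the following holds. Let $F$ be a $\delta$-small solution on $[0,T]$ with $\int_0^T\|\E\|_\infty^{3/2}\le1$, and let $|f_0|\le m$ for a $K$-profile $m$. Then on $[0,T]$
\begin{equation}\label{gbound}
|g|\le C_*\,m(Z)\big(1+Z^3\vv^{-6}\big).
\end{equation}
\end{proposition}

\subsection{Overview and Idea of the Proof}
\begin{itemize}
\item \emph{Tail.} We use the maximum principle with barriers that follow the slowing down of fast particles; see \cite{CSS} for barriers in Landau theory. The field costs a factor $\exp(C\int\|\E\|_\infty^{3/2})$, and finite energy makes $\theta^{3/2}$ integrable.
\item \emph{Bulk.} The modulation removes the slow heating, so that $g$ has the size of the mass of the tail. All our rates are subexponential, so a qualitative Liouville theorem is enough to transfer them from the tail to the bulk. Its last step is the analysis of the macroscopic equations, as in \cite{DGO}.
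\item \emph{Uniqueness.} We estimate the difference of two solutions in a weighted sup norm. The local argument is in the spirit of Koch and Lamm \cite{KL}. An exponential integrability bound reduces the loss at large velocity to a logarithm, which finite energy absorbs.
\item \emph{Field.} Fast particles cross $\Omega$ many times before they are deflected. Their distribution is therefore averaged along billiard orbits, and the bulk screens their charge. Orbit averaging of fast ions is familiar at a formal level in plasma physics \cite{C}. The role of $H^1$ first integrals is known from problems with a large drift \cite{BHN}.
\end{itemize}

\subsection{Organization of the Paper}
Sections \ref{S:pre} and \ref{S:ext} contain the tools. Section \ref{S:bulk} treats the bulk, and Section \ref{S:tail} proves Proposition \ref{boot}. Theorem \ref{main} and Corollary \ref{thresh} are proved in Section \ref{S:main}, Theorem \ref{field} in Section \ref{S:field}, and Theorem \ref{gauss} in Section \ref{S:gauss}.

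\section{Preliminaries: Profiles and Coefficients}\label{S:pre}

A profile satisfies $\lambda^{-K}m(z)\le m(\lambda z)\le\lambda^{-5}m(z)$ for $\lambda\ge1$. In particular $m(1)\mu^{1/2}\ls m$ and $R^5m(R)\ls\Theta$. Suppose $\|m\|<\infty$. Since $z^5m$ is nonincreasing and $\mathrm dt=3R^2\dd R$,
\begin{equation}\label{prof}
(1+\log z)z^5m(z)+[m]\ls\|m\|,\qquad \int_0^\infty\theta^{3/2}\dd t\ls\|m\|^{3/2},\qquad \int_0^t\theta=o(R(t)).
\end{equation}
Since $r^2\dd r=Z^2\dd Z$ at fixed $t$, we also have
\begin{equation}\label{mZ}
\|m(Z)\|_*\ls\theta,\qquad \int r\,m(Z)\dd v\ls R\theta,\qquad [m(Z)]\ls\Theta,\qquad \theta\vv^{-K}\le Z^3m(Z)\le\theta .
\end{equation}

\begin{lemma}[Coefficient Bounds]\label{coef}
We have $|a[g]|+|b[g]|\ls\|g\|_*$, and $|\phi_g|+|\E_g|\ls\|g\|_*$ if $\iint g=0$. For $r\ge1$,
\begin{equation}\label{expand}
\tr a[g]=2\rho[g]r^{-1}+O([g]r^{-2}),\qquad b[g]=-2\rho[g]r^{-2}\omega+O([g]r^{-3}).
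\end{equation}
The matrix $\sigma$ is positive. Its eigenvalues are $\rho_0r^{-3}(1+O(1/r))$ on $\omega$ and $\rho_0r^{-1}(1+O(1/r))$ on $\omega^\perp$. As quadratic forms,
\begin{equation}\label{forms}
a[|g|]\ls[g]\,\sigma,\qquad a[|g|]\ls\|g\|_{\infty,7/2}\vv^{3/2}\sigma .
\end{equation}
\end{lemma}

\begin{proof}
The first bounds follow from the local integrability of the kernels and the elliptic $W^{2,p}$ estimate. For \eqref{expand}, expand the kernels $2|v-v_*|^{-1}$ and $-2(v-v_*)|v-v_*|^{-3}$ about $v_*=0$ when $|v_*|\le r/2$. On the complement use
\[
\int_{|v_*|>r/2}|v_*|^{-k}|v-v_*|^{-j}\dd v_*=C_{k,j}r^{3-k-j}\qquad(k>3,\ j=0,1,2).
\]
The eigenvalues follow from \eqref{expand}, isotropy and the identity $b[\mu]=-2\sigma v$. Finally,
$\Phi(v-v_*)\omega\cdot\omega=|v_*\times\omega|^2|v-v_*|^{-3}$ is at most $8|v_*|^2r^{-3}$ in the first region and $|v-v_*|^{-1}$ in the second. Hence $a[|g|]\omega\cdot\omega$ is bounded both by $C[g]r^{-3}$ and by $C\|g\|_{\infty,7/2}r^{-3/2}$. Together with $\tr a[|g|]\ls\|g\|_{\infty,7/2}r^{-1}$, this gives \eqref{forms}.
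\end{proof}

Consequently, if $[G-\mu]$ is small, then
\begin{equation}\label{ell}
\tfrac12\sigma\le a[G]\le2\sigma,\qquad |b[G]|_{\sigma^{-1}}\ls1,\qquad \tr a[G]\ge\rho_0/r\ \text{ for large }r .
\end{equation}

\section{Extension Across the Boundary and Its Consequences}\label{S:ext}

\subsection{Mirror Extension}
We use the construction of \cite{GHJO,DGO} in weak form. Near a boundary point take normal coordinates $x=\Psi(y)$, with $\Omega=\{y_3<0\}$. Put $P=D\Psi$, $v=Pw$ and $\mathsf R={\rm diag}(1,1,-1)$. On $\{y_3=0\}$ we have $P\mathsf R=\mathcal R_xP$. Also $\mathrm dx\dd v=J\dd y\dd w$ with $J=(\det P)^2$, and
\[
v\cdot\nabla_x=w\cdot\nabla_y-\Gamma\cdot\nabla_w,\qquad \Gamma=P^{-1}D^2\Psi(w,w),\qquad w\cdot\nabla_yJ=J\,\nabla_w\cdot\Gamma .
\]
Extend scalars to $y_3>0$ by composing with $(y,w)\mapsto(\mathsf Ry,\mathsf Rw)$. For the vectors $\Gamma$ and $P^{-1}H$, multiply in addition by $\mathsf R$; for matrices $P^{-1}aP^{-T}$, conjugate by $\mathsf R$. A bar denotes the extension.

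If $\zeta$ is Lipschitz and supported in the doubled chart, then $\zeta(y,w)+\zeta(\mathsf Ry,\mathsf Rw)$ satisfies \eqref{spec}. Apply this to $\zeta/\bar J$, which is again Lipschitz. Then \eqref{weak} gives
\begin{equation}\label{ext}
(\partial_t+w\cdot\nabla_y)\bar h=\nabla_w\cdot\bar H+\bar\Gamma\cdot\nabla_w\bar h+\bar S,\qquad |\bar\Gamma|\ls|w|^2,
\end{equation}
across $\{y_3=0\}$. Conversely, a test function has a Lipschitz extension, so \eqref{ext} implies \eqref{weak} in the chart. The isotropy of $\sigma$ and the relation $P\mathsf R=\mathcal R_xP$ show that $\bar\sigma$ is continuous across $\{y_3=0\}$. Thus
\begin{equation}\label{sigbar}
\bar\sigma\gtrsim\langle w\rangle^{-3},\qquad |\nabla_{y,w}\bar\sigma|\ls\langle w\rangle .
\end{equation}

\begin{lemma}[Chain Rule]\label{chain}
Let $h=(h_i)$ be a finite family satisfying \eqref{weak}, with locally square integrable data. Let $\Upsilon\in C^2$, and suppose that $D^2\Upsilon$ is bounded or that $h$ is locally bounded. Then $h$ is continuous in time with values in $L^2(\Omega\times B_L)$ for each $L$, and
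\[
Y\Upsilon(h)=\nabla\cdot(\partial_i\Upsilon\,H_i)-\partial_{ij}\Upsilon\,H_i\cdot\nabla h_j+\partial_i\Upsilon\,S_i
\]
holds against test functions, with datum $\Upsilon(h_0)$.
\end{lemma}

\begin{proof}
By a partition of unity in $x$, it suffices to treat \eqref{ext}. Mollify in $(y,w)$. The commutator with $w\cdot\nabla_y$ tends to zero in $L^2_{\rm loc}$ by Friedrichs' lemma. Apply the ordinary chain rule and pass to the limit, using $\nabla\bar h,\bar H,\bar S\in L^2_{\rm loc}$. The same computation for the square of the difference of two mollifications gives the continuity in time.
\end{proof}

\begin{lemma}[Comparison Principle]\label{comp}
Let $0\le G\le C\vv^{-4}$, and let $\E(t,x)$ and $c(t,x,v)$ be bounded. Suppose that $h\in L^2+L^\infty$ satisfies
$Yh+\E\cdot\nabla h-a[G]:\nabla^2h-ch=S$. If $h(0)\le0$, and $S\le0$ on $\{h>0\}$, then $h\le0$.
\end{lemma}

\begin{proof}
Use Lemma \ref{chain} with convex approximations of $h_+$ that vanish for $h\le0$. This gives $(Y+\E\cdot\nabla-a:\nabla^2)h_+\le\|c\|_\infty h_+$. Test with $\psi=\vv^{-4}$, after a radial cutoff. Since $|\E\cdot\nabla\psi|+|\partial_{ij}(a_{ij}\psi)|\le C\psi$, Gronwall's inequality gives $\iint h_+\psi=0$.
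\end{proof}

So a barrier need only be a supersolution for $r\ge r_0$, provided that it dominates the solution for $r\le r_0$.

Here is a first application. Let $\PP_GF=0$ and $|F_0-\mu|\le m$. Then $|\PP_G(F-\mu)|\ls\|G-\mu\|_*\mu^{1/2}$ and $|\PP_Gm|\le Cm$. Hence
\begin{equation}\label{short}
|F(t)-\mu|\le e^{Ct}\Big(1+\frac C{m(1)}\int_0^t\|G-\mu\|_*\Big)m,
\end{equation}
where $C$ depends on $K$, $\Omega$ and $\sup_t\|G\|_{\infty,4}$.

\subsection{Local Estimates}
Let $Q_\varrho=(-\varrho^2,0]\times B_{\varrho^3}\times B_\varrho$.

\begin{theorem}[Golse, Imbert, Mouhot and Vasseur \cite{GIMV}]\label{DG}
Let $A$ be measurable and symmetric, with $\Lambda^{-1}\le A\le\Lambda$, and let $|B|\le\Lambda$. Suppose that $h\in L^\infty_tL^2_{x,v}$, $\nabla h\in L^2$ and
$Yh=\nabla\cdot(A\nabla h)+B\cdot\nabla h+S$ in $Q_1$. Then
\[
\|h\|_{C^{\alpha_0}(Q_{1/2})}\le C\big(\|h\|_{L^2(Q_1)}+\|S\|_{L^\infty(Q_1)}\big),
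\]
where $C$ and $\alpha_0\in(0,1)$ depend only on $\Lambda$.
\end{theorem}

For the same equation, Lemma \ref{chain} with a cutoff gives Caccioppoli's inequality
\begin{equation}\label{cacc}
\varrho^2\fint_{Q_\varrho}|\nabla h|^2\ls\Big(\osc_{Q_{2\varrho}}h+\varrho^2\|S\|_\infty\Big)^2\qquad(\varrho\le1).
\end{equation}
It remains true if the initial time cuts the cylinder, with $\nabla h$ extended by zero.

By \eqref{ext}, both estimates apply up to $\partial\Omega$. Consider a locally bounded family of solutions with $A\simeq\sigma$ and locally bounded drifts and sources. It is equicontinuous on compact sets away from the initial time, and its gradients are bounded in $L^2_{\rm loc}$. We call this \emph{local compactness}.

\begin{lemma}[Conservation Laws]\label{cons}
A $\delta$-small solution conserves mass, energy and angular momentum, and $\|\partial_t\phi\|_\infty\ls[f]$.
\end{lemma}

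\begin{proof}
Test with $\zeta(x)$, $|v|^2$ and $U\cdot v$, cut off radially. The cutoff is removed by dominated convergence, and the collision terms vanish by the symmetry $v\leftrightarrow v_*$. Put $\mathbf j=\int vf\dd v$.

The first choice gives $\frac{\mathrm d}{\mathrm dt}\int\rho[f]\zeta=\int\mathbf j\cdot\nabla_x\zeta$. Hence $\|\partial_t\phi\|_{W^{1,4}}\ls\|\mathbf j\|_{L^4}\ls[f]$. The second gives $\frac{\mathrm d}{\mathrm dt}\iint|v|^2F=2\int\E\cdot\mathbf j=-\frac{\mathrm d}{\mathrm dt}\int|\E|^2$.

The third gives the torque $-\int(\rho_0-\Delta_x\phi)U\cdot\nabla_x\phi$. This vanishes on integrating by parts, because $\nabla_xU$ is skew, $U\cdot n=0$, and $\partial_n\phi\,(U\cdot\nabla_x\phi)=0$ on $\partial\Omega$ under either boundary condition.
\end{proof}

\section{Rigidity of the Thermal Bulk}\label{S:bulk}

\begin{lemma}[Modulation Bounds]\label{mod}
For a $\delta$-small solution with $\delta$ small,
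\[
|\dot\alpha|\ls\|g\|_*,\qquad |U|\ls\iint r|g|\ls\big(\|g\|_*[g]\big)^{1/2},\qquad |\PP_Fg|\ls\|g\|_*\mu^{1/2}.
\]
Moreover $M_{(\beta,0)}=\mu_e$ with $e=\mathcal E-\iint r^2g+O(\|g\|_*)$.
\end{lemma}

\begin{proof}
The two weights in \eqref{orth} satisfy \eqref{spec} and are annihilated by $v\cdot\nabla_x$. Also $\Q[F,F]=\Q[F,g]+\Q[g,M_\alpha]$ and $\E=\E_g$. So the corresponding moments of $F$ have derivatives $O(\|g\|_*)$, and so does $\alpha$. Conservation of angular momentum gives $\rho_0\int|U|^2=-\iint(U\cdot v)g$, which is the second bound. The third now follows from \eqref{geq}. The last claim is conservation of energy: $\mathcal E=e+\rho_0\int|U|^2+\iint r^2g+\int|\E|^2$.
\end{proof}

\begin{lemma}[Liouville Theorem]\label{liou}
Let $h$ be defined for $t\le0$, with $|h|\le C\vv^{-6}$ and $\iint h=0$. Suppose that
\[
Yh-\Q[\mu,h]-\Q[h,\mu]-2(\E_h\cdot v)\mu=\lambda(t),\qquad \lambda\in L^\infty_{\rm loc}((-\infty,0];\mathcal N).
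\]
Then $h(t)\in\mathcal N$ for all $t$.
\end{lemma}

\begin{proof}
Let $k(t)\in\mathcal N$ have the same kinetic energy and angular momentum as $h(t)$. The computation in Lemma \ref{cons} gives $k'=\lambda$. Elements of $\mathcal N$ have zero density and are stationary solutions for $\lambda=0$. Subtracting $k$, we may assume that $\lambda=0$ and that these moments of $h$ vanish. We must show that $h=0$.

\step1{Gaussian Decay} We have $|(Y-\sigma:\nabla^2)h|\le C\vv^2\mu$. For large $r$, Lemma \ref{coef} shows that $-\sigma:\nabla^2\mu^{3/4}\gtrsim r^{-1}\mu^{3/4}$, and that $(1+T+t+r^3)^{-2}$ is a supersolution on $[-T,0]$. By Lemma \ref{comp}, $|h|\le C\mu^{3/4}+C(1+T+t+r^3)^{-2}$ with $C$ independent of $T$. Letting $T\to\infty$ gives $|h|\le C\mu^{3/4}$.

\step2{Entropy} We can now test the equation for $h^2$ with $\mu^{-1}$. Let $\mathsf P$ be the $L^2_v$ projection onto the span of $\{1,v,|v|^2\}\mu^{1/2}$. The coercivity of the linearized operator \cite[Lemma 5]{G02} gives
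\[
-\int\big(\Q[\mu,h]+\Q[h,\mu]\big)\frac h\mu\dd v\ge c\int\vv^{-1}\big|(I-\mathsf P)(\mu^{-1/2}h)\big|^2\dd v .
\]
Hence $\mathcal H=\frac12\iint h^2/\mu+\int|\E_h|^2$ is bounded and nonincreasing, and the right side above is integrable in $(t,x)$. By local compactness, a subsequence of $h(t-n)$ converges to a solution $(\mathfrak a+\mathfrak b\cdot v+\mathfrak c|v|^2)\mu$. Its coefficients are continuous functions of $(t,x)$, and $\mathfrak b\cdot n=0$ on $\partial\Omega$.

\step3{Macroscopic Equations} Let $\hat\phi$ be the potential of the limit. Comparing powers of $v$, we find
\[
\nabla_x\mathfrak c=0,\qquad \partial_t\mathfrak c\,I+\nabla_x^{\rm sym}\mathfrak b=0,\qquad \partial_t\mathfrak b+\nabla_x(\mathfrak a+2\hat\phi)=0 .
\]
Zero mass and energy give $\mathfrak c=0$ and $\int\mathfrak a=0$. Then $\mathfrak b(t)\in\mathcal K$, and zero angular momentum gives $\mathfrak b=0$. Thus $\mathfrak a+2\hat\phi$ is constant in $x$, and
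\[
0=\int\mathfrak a(\mathfrak a+2\hat\phi)=\int\mathfrak a^2+2\rho_0^{-1}\int|\nabla_x\hat\phi|^2.
\]
So the limit vanishes, and $\mathcal H(-n)\to0$ along the subsequence. By monotonicity $\mathcal H\equiv0$.
\end{proof}

\begin{lemma}[Compactness]\label{blow}
Let $F_i$ be $\delta$-small solutions on $[0,t_i]$ with $t_i\to\infty$. Let $\nu_i>0$ and $h_i(t)=g_i(t_i+t)/\nu_i$. Assume that, for each $L$, $[f_i(t_i+t)]\to0$ uniformly on $[-L,0]$, and that for large $i$
\[
|h_i|\le C\vv^{-6}+\epsilon_i(v)\quad\text{on }[-L,0].
\]
Here $C$ is independent of $L$, and $\epsilon_i$ is bounded in $L^1$ and tends to $0$ in $L^\infty$. Then a subsequence of $h_i$ converges locally uniformly to some $h$, and:
\begin{enumerate}
\item if $\rho[h_i]-\rho[h]$ converges weakly to a function $\rho_*(x)$ independent of $t$, then $\rho[h]+\rho_*=-\Delta_x\mathcal D\rho_*$;
\item if $\epsilon_i\to0$ in $L^1$, then $\|h_i(0)\|_*\to0$.
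\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{mod} and local compactness give the convergence, and $|h|\le C\vv^{-6}$. Since $|a[\epsilon_i]|\ls\|\epsilon_i\|_1^{2/3}\|\epsilon_i\|_\infty^{1/3}$, we have $a[h_i]\to a[h]$. Also $\alpha_i\to0$ and $|U_i|^2/\nu_i\to0$, while $\dot\alpha_i/\nu_i$ is bounded. In case (1), the limit of \eqref{geq} is therefore the equation of Lemma \ref{liou}, except that the field is generated by the neutral charge $\rho[h]+\rho_*$. This equation has the stationary solution
\[
h_*=-\Big(2\mathcal D\rho_*-2\fint_\Omega\mathcal D\rho_*+\rho_0^{-1}\fint_\Omega\rho_*\Big)\mu ,
\]
with $\lambda=0$ and potential $\mathcal D\rho_*$. Lemma \ref{liou} gives $h-h_*\in\mathcal N$, so $\rho[h]=\rho[h_*]$. This proves (1).

In case (2), $\|h_i-h\|_*\to0$ locally uniformly in $t$, so $\rho_*=0$ and $h\in\mathcal N$. Since $h$ satisfies \eqref{orth}, it vanishes.
\end{proof}

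\section{Barrier Estimates: Proof of the Bootstrap Proposition}\label{S:tail}

Put $n=\max\{1,\sup_{t\le T}\|g(t)\|_*/\theta(t)\}$, $W_1=m(Z)$ and $W_2=Z^3m(Z)\vv^{-6}$.

\step1{Barriers} Both functions have the form $W=k(Z)\vv^{-j}$ with $j\in\{0,6\}$, $2k\le-zk'\le Kk$ and $z^2|k''|\ls k$. For $r\ge1$ the radial derivative $W_r$ is negative, and
\[
|W_r|\simeq\big(r^2Z^{-3}+jr^{-1}\big)W,\qquad |W_{rr}|\ls r^{-1}|W_r|,\qquad |\partial_tW|\le\tfrac13r^{-2}|W_r| .
\]
For radial $W$ and $a=a[F]$,
\begin{equation}\label{radial}
a:\nabla^2W=(a\omega\cdot\omega)(W_{rr}-W_r/r)+(\tr a)W_r/r .
\end{equation}
By \eqref{ell} and $\rho_0>5$, we get $(\partial_t-a:\nabla^2)W\ge3r^{-2}|W_r|$ for $r\ge r_0$, with $r_0$ large. Distinguishing whether or not $\|\E\|_\infty\le r^{-2}$, we also get
\[
|\E\cdot\nabla W|\le r^{-2}|W_r|+\|\E\|_\infty^{3/2}r|W_r|\le r^{-2}|W_r|+C_0\|\E\|_\infty^{3/2}W .
\]
Let $A(t)=\exp(C_0\int_0^t\|\E\|_\infty^{3/2})$, so that $A\simeq1$. Since $F\ls r^{-5}$, for $r\ge r_0$ we obtain
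\[
\PP_F(AW_1)\ge(cZ^{-3}-Cr^{-5})AW_1,\qquad \PP_F(AW_2)\ge(cr^{-3}-Cr^{-5})AW_2 .
\]
By Young's inequality, $Cr^{-5}\le cZ^{-3}+C'Z^3r^{-10}$. So the first expression is at least $-C'r^{-4}AW_2$. Enlarging $r_0$ and using \eqref{mZ}, we find
\[
\PP_F\big(A(W_1+nW_2)\big)\gtrsim nr^{-3}W_2\gtrsim n\theta\mu^{1/2}\gtrsim|\PP_Fg|\qquad(r\ge r_0).
\]
For $r\le r_0$ we have $|g|\le n\theta\ls nW_2$, and initially $|g|\ls m\le W_1$. Lemma \ref{comp} yields
\begin{equation}\label{tail}
|g|\ls W_1+nW_2 .
\end{equation}
It matters that the coefficient of $W_1$ does not involve $n$.

\step2{Bound on $n$} If the proposition fails, there are $\delta_i$-small solutions with $\delta_i\to0$, and profiles $m_i$, for which $n_i\to\infty$. Choose $t_i$ such that $\|g_i(t_i)\|_*\ge\nu_i/2$, where $\nu_i=n_i\theta_i(t_i)$. By \eqref{short} and Gronwall's inequality, $\|g_i(t)\|_*\le C(t)m_i(1)$, whereas $\theta_i\ge R^{-K}m_i(1)$. Hence $t_i\to\infty$.

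On $[t_i/2,t_i]$, \eqref{tail} gives
\[
\frac{|g_i|}{\nu_i}\ls\vv^{-6}+\frac{m_i(Z(t_i,v))}{n_i\theta_i(t_i)} .
\]
By \eqref{mZ}, the last term is $O(1/n_i)$ in $L^1\cap L^\infty$. Lemma \ref{blow}(2) gives $\|g_i(t_i)\|_*/\nu_i\to0$, a contradiction. Thus $n\ls1$, and \eqref{tail} becomes \eqref{gbound}.\qed

\section{Proof of the Main Theorem}\label{S:main}

\subsection{Global Existence and Decay}

\begin{lemma}[Local Existence]\label{local}
If $F_0$ is normalized, $|f_0|\le m$ and $\|m\|$ is small, then there is a solution on $[0,1]$ with $|f|\ls m$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the closed convex subset of $L^1_{t,x,v}$ given by $G\ge0$, $\iint(G-\mu)=0$ and $|G-\mu|\le C_1e^{C_2t}m$. For $G\in\mathcal C$, consider $\PP_GF=0$ with datum $F_0$.

After multiplication by $e^{-\lambda t}$, the associated bilinear form is coercive on test functions. Indeed, the boundary term vanishes by \eqref{spec}, and the value of the form at $(\varphi,\varphi)$ is
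\[
\tfrac12\|\varphi(0)\|_2^2+\iiint\big((\lambda-4\pi G)\varphi^2+a[G]\nabla\varphi\cdot\nabla\varphi\big).
\]
Lions' version of the Lax--Milgram theorem \cite{L} needs only this coercivity and continuity in the first argument. It gives a solution with $F,|\nabla F|_\sigma\in L^2$. By Lemma \ref{comp}, $F$ is unique and nonnegative.

The equation conserves mass. By \eqref{short}, $F\in\mathcal C$ if $C_1$ and then $C_2$ are large and $\|m\|$ is small. Local compactness and the envelope show that the map $G\mapsto F$ has relatively compact range. It is continuous, because one can pass to the limit in the linear problem, whose solution is unique. Schauder's theorem gives a fixed point.
\end{proof}

Suppose that a $\delta$-small solution on $[0,T]$ satisfies \eqref{gbound}. By \eqref{mZ} and Lemma \ref{mod},
\begin{equation}\label{conseq}
|g|\ls m,\qquad\|g\|_*\ls\theta,\qquad [g]\ls\Theta,\qquad |U|\ls R\theta,\qquad |M_\alpha-\mu_{\mathcal E}|\ls\Theta\mu^{1/2}.
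\end{equation}
Since $|\mathcal E-\mathcal E_\mu|\ls\|m\|$, this gives \eqref{stab} and \eqref{decay}. In particular $|f|$ lies below the profile $C(m+\|m\|z^{-K})$, and $\int_0^T\|\E\|_\infty^{3/2}\ls\|m\|^{3/2}$ by \eqref{prof}. These constants do not depend on $T$.

If $\e_0$ is small, Lemma \ref{local} extends $F$ to $[0,T+1]$, and the extension meets the hypotheses of Proposition \ref{boot}. So \eqref{gbound} holds on $[0,T+1]$. Induction from $T=0$ gives a global solution satisfying \eqref{stab} and \eqref{decay}. Theorem \ref{DG} gives its H\"older continuity.

\subsection{Uniqueness}
We need a variant of a standard potential estimate.

\begin{lemma}\label{pot}
Let $A,B$ be as in Theorem \ref{DG}, and let $YG=\nabla\cdot(A\nabla G+H)+B\cdot\nabla G+S$ in $Q_2$. Suppose that $H,S\in L^2$ vanish for $t<-t_1$, and that $G$ is continuous at $0$. Then
\[
|G(0)|\ls\|G\|_{L^2(Q_1)}+\sum_{j\ge0}\pi_j,\qquad \pi_j=\min\{2^{-j},\sqrt{t_1}\}\Big(\fint_{Q_{2^{-j}}}|H|^2+S^2\Big)^{1/2}.
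\]
\end{lemma}

\begin{proof}
Write $Q^j=Q_{2^{-j}}$, and extend $A$ and $B$ by $I$ and $0$. Let $w_j$ solve the equation in the whole space, with zero data and with sources $(H,S)\mathbf 1_{Q^j}$. The energy estimate gives $\sup_t\|w_j\|_2^2\ls\int_{Q^j}(|H|^2+S^2)$. Since $w_j=0$ for $t<-\min\{4^{-j},t_1\}$, we get $\fint_{Q^j}w_j^2\ls\pi_j^2$.

Now $G-w_0$ solves the equation without sources in $Q^0$, and $w_j-w_{j+1}$ does so in $Q^{j+1}$. By Theorem \ref{DG}, $|G-w_0|\ls\|G\|_2+\pi_0$ on $Q^1$, and $|w_j-w_{j+1}|\ls\pi_j+\pi_{j+1}$ on $Q^{j+2}$. Summing these bounds gives $(\fint_{Q^{j+1}}G^2)^{1/2}\ls\|G\|_2+\sum_i\pi_i$. Let $j\to\infty$.
\end{proof}

Let $F_2$ be the solution constructed above, and let $F_1$ be any solution with the same datum. Start from the last time up to which they agree. By \eqref{stab} and \eqref{short}, there is then a time interval $[0,T]$ on which $|f_1|,|f_2|\le m$, for a new $K$-profile $m$ with $\delta:=\|m\|\ls\e_0$. It suffices to show that $F_1=F_2$ when $\delta$ and $T$ are small.

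Let $d=F_1-F_2$ and suppose that $D=\sup_{t\le T}\|d\|_{\infty,7/2}>0$. Put
\[
G=\vv^{7/2}d/D,\qquad h=f_2/m,\qquad \ell=1+\log\vv,\qquad a_i=a[F_i],\qquad Y_2=Y+\E_{f_2}\cdot\nabla .
\]
Then $\sup|G|=1$, $G(0)=0$ and $|h|\le1$. The difference satisfies
\[
Y_2d=\Q[F_1,d]+\nabla\cdot\big(a[d]\nabla f_2-b[d]f_2-\E_df_1\big)+\Q[d,\mu]-\E_d\cdot\nabla\mu .
\]
By Lemma \ref{coef}, the vector in parentheses has $\sigma^{-1}$-norm at most $CD\vv^{3/2}m(1+|\nabla h|_\sigma)$. By \eqref{prof}, $\vv^5m\ls\delta/\ell$. Conjugating by the weights therefore gives
\begin{equation}\label{Gh}
\begin{gathered}
Y_2G=\nabla\cdot(a_1\nabla G+H)+B\cdot\nabla G+S,\qquad Y_2h=\nabla\cdot(a_2\nabla h)+B'\cdot\nabla h+S',\\
|H|_{\sigma^{-1}}\ls\frac\delta\ell(1+|\nabla h|_\sigma),\qquad |S|\ls1+|H|_{\sigma^{-1}},\qquad |B|_{\sigma^{-1}}+|B'|_{\sigma^{-1}}+|S'|\ls1 .
\end{gathered}
\end{equation}

\step1{Exponential Integrability} Let $\Lambda\ge1$, and assume that $\Lambda\delta$ is small. The function $\tilde G=\pm\Lambda\ell G$ satisfies an equation of the same form as $G$, with
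\[
|\tilde H|_{\sigma^{-1}}\ls\Lambda\delta(1+|\nabla h|_\sigma),\qquad|\tilde B|_{\sigma^{-1}}\ls1,\qquad|\tilde S|\ls\Lambda\ell+|\tilde H|_{\sigma^{-1}}.
\]
Let $\Xi=\tilde G+h^2-q$, where $q=(4+C_1\Lambda t)\ell+\epsilon\vv$, $0<\epsilon<1$ and $C_1\Lambda T\le1$. By Lemma \ref{chain},
\[
Y_2e^\Xi=\nabla\cdot(e^\Xi X)+e^\Xi\big\{-X\cdot\nabla\Xi-2|\nabla h|_{a_2}^2+\tilde B\cdot\nabla\tilde G+\tilde S+2h(B'\cdot\nabla h+S')-Y_2q\big\},
\]
where
\[
X=a_1\nabla\tilde G+\tilde H+2ha_2\nabla h=a_1\nabla\Xi+\big(a_1\nabla q+\tilde H+2h(a_2-a_1)\nabla h\big).
\]
The last parenthesis has $\sigma^{-1}$-norm at most $C(1+\Lambda\delta|\nabla h|_\sigma)$. Substitute $\nabla\tilde G=\nabla\Xi-2h\nabla h+\nabla q$ and use \eqref{ell} and Young's inequality. The braces are then at most
\[
-\tfrac14|\nabla\Xi|_\sigma^2-\tfrac12|\nabla h|_\sigma^2+(C-C_1)\Lambda\ell .
\]
Take $C_1=C$ and test with $\chi^2(|v|/L)$. The two negative terms absorb the cutoff error up to $CL^{-1}\iint e^\Xi$, and this integral is finite because $\epsilon>0$. Letting $L\to\infty$ and then $\epsilon\to0$, we obtain
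\begin{equation}\label{expint}
\sup_{t\le T}\iint\vv^{-5}e^{\Lambda\ell|G|}\ls1 .
\end{equation}

\step2{Pointwise Bound} Fix $(t_0,x_0,v_0)$ with $0<t_0\le T$. Work in a doubled chart, or in the original variables if $x_0$ is far from $\partial\Omega$. Let $(y_0,w_0)$ be the corresponding point, $\sigma_0=\bar\sigma(y_0,w_0)$, and $\varrho=\eta\langle v_0\rangle^{-4}$ with $\eta$ small. Change variables by
\[
t=t_0+\varrho^2t',\qquad y=y_0+\varrho^2t'w_0+\varrho^3\sigma_0^{1/2}y',\qquad w=w_0+\varrho\sigma_0^{1/2}w' .
\]
By \eqref{sigbar}, $\bar\sigma\simeq\sigma_0$ on $Q_2$. So the equations \eqref{Gh} become uniformly elliptic there. The drifts, including $\bar\Gamma$, are $O(\varrho\langle v_0\rangle^{7/2})=O(1)$. The new sources satisfy $|S'|\ls1$ and $|H|+|S|\ls\eta+\delta|\nabla h|$. The initial time is $-t_1$, with $t_1=t_0/\varrho^2$. Before it we extend $G,H,S,\nabla h$ by zero.

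Let $\varrho_*=\min\{1,\sqrt{t_1}\}$. By \eqref{cacc} and Theorem \ref{DG} applied to $h$,
\[
s^2\fint_{Q_s}|\nabla h|^2\ls\min\{1,(s/\varrho_*)^{2\alpha_0}\}\qquad(0<s\le1).
\]
Hence $\sum_j\pi_j\ls\eta+\delta$ in Lemma \ref{pot}.

In the original variables, each time slice of $Q_1$ has volume at least $c\eta^{12}\langle v_0\rangle^{-57}$. Apply Jensen's inequality to the convex function $\cosh\sqrt{\,\cdot\,}$ and use \eqref{expint}. This gives
\[
\cosh\big(c\Lambda\ell(v_0)\|G\|_{L^2(Q_1)}\big)\le C_\eta\langle v_0\rangle^{62},\qquad\text{so}\qquad\|G\|_{L^2(Q_1)}\le C_\eta'/\Lambda .
\]
Lemma \ref{pot} now yields $|G(t_0,x_0,v_0)|\le C(C'_\eta/\Lambda+\eta+\delta)$. Choose $\eta$, then $\Lambda$, and then $\delta$ and $T$, so that the right side is at most $\frac12$. This contradicts $\sup|G|=1$, and uniqueness follows.

\subsection{The Leading Term}
Here constants may depend on $m$. By Lemma \ref{mod} and \eqref{conseq}, \eqref{lead} reduces to
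\begin{equation}\label{entail}
\iint r^2g(t)=\mathcal T(t)+o(R^5m(R)).
\end{equation}
Fix a large $t$ and $\eta\in(0,1)$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $0\le s\le t$ put
\[
\varphi(s,v)=y_+^{2/3}\chi\big(y/(\eta t)\big),\qquad y=r^3-6\rho_0(t-s).
\]
On its support $r^3\ge\eta t$, $|\varphi_r|\le C_\eta r$ and $|\varphi_{rr}|\le C_\eta$. Also $\partial_s\varphi=2\rho_0r^{-2}\varphi_r$. By \eqref{expand}, \eqref{radial} and $|\rho[f]|+|\E|\ls\theta$,
\[
\big|\partial_s\varphi+\E\cdot\nabla\varphi+a[F]:\nabla^2\varphi+2b[F]\cdot\nabla\varphi\big|\le C_\eta\big(r\theta(s)+r^{-2}\big).
\]
Test \eqref{VPL} with $\varphi$, and use $F\ls m$ and \eqref{prof}. With $R=R(t)$,
\[
\Big|\iint F(t)\varphi(t)-\iint F_0\varphi(0)\Big|\le C_\eta R^4m(R)\Big(1+\int_0^t\theta\Big)=o(R^5m(R)).
\]
The contribution of $M_\alpha$ to the first integral is exponentially small. Removing $\chi$ from $\iint g(t)\varphi(t)$ and from $\iint F_0\varphi(0)$ costs $O(\eta^{5/3}R^5m(R)+\theta)$, by \eqref{gbound}. Let $t\to\infty$ and then $\eta\to0$ to get \eqref{entail}.

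If $F_0\ge cm$ for large $r$, then $\mathcal T\gtrsim\Theta$ for large $t$, and the last assertion of Theorem \ref{main} follows.\qed

\subsection{Proof of Corollary \ref{thresh}}
The function $m_L=\e m(z)(1+z/L)^{-1}$ is a $(K+1)$-profile. Its norm is finite and increases continuously from $0$ to $\infty$ with $L$. Choose $L$ so that $\|m_L\|=\e_1$, a small constant independent of $\e$. Let $F_0=(1-\tau)\mu+m_L$, where $\tau=O(\e)$ restores the mass. Then $|f_0|\ls m_L\le\e m$, and Theorem \ref{main} shows that $F(t)\to\mu_{\mathcal E}$. But $\mathcal E-\mathcal E_\mu\ge c\e_1-C\e$, which proves the first claim.

Taking $m=z^{-5}$ gives instability for every $k\le5$. For $k>5$, stability is \eqref{stab}.\qed

\section{Orbit Averaging: Asymptotics of the Electric Field}\label{S:field}

We prove Theorem \ref{field}. In this section $R=R(T)$, and constants may depend on the solution and on an integer $j\ge2$. Since $\mathcal E=\mathcal E_\mu$, we have $[f(t)]\to0$. Put
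\[
V_j=\{R/j\le r\le jR\},\qquad \|\varphi\|_j^2=\frac1{R^3m(R)^2}\iint_{\Omega\times V_j}\varphi^2,\qquad D_j(t)=\big\||\nabla F(t)|_\sigma\big\|_j^2 .
\]
Write $a=a[F]$ and $b=b[F]$. On $V_j$ we have $F\ls m(R)$, $|b|\ls R^{-2}$ and $|\nabla F|+|\nabla_\omega F|\ls R^{3/2}|\nabla F|_\sigma$. Let $\chi$ be a radial cutoff equal to $1$ on $V_j$ and supported in $V_{2j}$, with $|\nabla\chi|\ls R^{-1}$.

\step1{Dissipation} Test the equation for $F^2$ with $\chi^2$. On the support of $\chi$ we have $|\nabla\chi|_\sigma^2+|b||\nabla\chi|+F\ls R^{-3}$. Also $R^{-1}\int_0^{2T}\|\E\|_\infty\ls1$ by \eqref{prof}. Hence
\begin{equation}\label{diss}
\int_0^{2T}D_j\dd t\ls1 .
\end{equation}

\step2{Absence of Fast Oscillations} We claim that, uniformly for $0\le l\le j$,
\begin{equation}\label{slow}
\fint_T^{2T}\|F(t)-F(t-l)\|_j^2\dd t\ls R^{-1/2}.
\end{equation}
The idea is that a small change of speed produces a time lag along billiard orbits. Let $\tau=R^{3/2}$, $\lambda=1-l/\tau$, $t_0\in[T-\tau,2T-\tau]$ and $\tilde t=t_0+\lambda(t-t_0)$. For a function $G$ write $\tilde G(t,x,v)=G(\tilde t,x,v/\lambda)$.

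We have $YF=\nabla\cdot H$ with $H=a\nabla F-(b+\E)F$, and hence $Y\tilde F=\lambda^2\nabla\cdot\tilde H$. For $t\ge T/2$ we have $|\E|\ls R^{-2}$, so $|H|_{\sigma^{-1}}\ls|\nabla F|_\sigma+R^{-1/2}m(R)$ on $V_{4j}$. With $D=D_{4j}(t)+D_{4j}(\tilde t)$, Lemma \ref{chain} gives
\[
\frac{\mathrm d}{\mathrm dt}\|\chi(F-\tilde F)\|_{2j}^2\ls(D^{1/2}+R^{-1/2})(D^{1/2}+R^{-3/2})\ls RD+R^{-2}.
\]
At any fixed time $s$, integration along rays gives
\[
\|F(s)-F(s,x,v/\lambda)\|_{2j}^2\ls(R/\tau)^2R^3D_{4j}(s)=R^2D_{4j}(s).
\]
Integrate the first inequality from $t_0$ to $t_0+\tau$, where $\tilde t=t-l$, and use the second at both ends. Then average in $t_0$. By \eqref{diss} the mean of $D_{4j}$ is $O(R^{-3})$, so we get the bound $C(\tau R^{-2}+R^{-1})$. This proves \eqref{slow}.

\step3{Duality} We claim that for $c\in C_c^\infty(0,\infty)$ and $\psi\in\overline{\mathcal V}$,
\begin{equation}\label{dual}
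\sup_{T\le t\le2T}\Big|\iint(F-F^\flat)(t)\,c(r/R)\psi(x,\omega)\Big|=o(\theta(T)).
\end{equation}
By \eqref{flat}, $\|F^\flat(t,\cdot,r\,\cdot)\|_{L^2(\Omega\times\mathbb S^2)}\ls m(Z)$. So by density we may assume that $\psi$ lies in a bounded spectral subspace of $\mathcal A$. For $0\le s\le t$ put
\[
\varphi(s)=c(r_1/R)\,(r_1/r)^{\mathcal A/2}\psi,\qquad r_1=\big(r^3-6\rho_0(t-s)\big)_+^{1/3}.
\]
This function is supported in a fixed $V_j$. The functions $\varphi,\mathcal A\varphi,\nabla_\omega\varphi,R\partial_r\varphi$ are bounded in $L^2(\Omega\times\mathbb S^2)$, uniformly in $(s,r)$. Moreover,
\[
\partial_s\varphi-2\rho_0r^{-2}\partial_r\varphi=\rho_0r^{-3}\mathcal A\varphi,\qquad \iint F_0\varphi(0)=\iint F^\flat(t)\,c(r/R)\psi ,
\]
where the second identity uses $r^2\dd r=r_1^2\dd r_1$.

Since $\varphi$ takes values in $\mathcal V$, it satisfies $Y\varphi=\partial_s\varphi$ in the sense of \eqref{weak}. Apply Lemma \ref{chain} to the product $F\varphi$. The integral in \eqref{dual} then equals
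\[
\int_0^t\!\!\iint\Big\{F\big(\partial_s\varphi+(b+\E)\cdot\nabla\varphi\big)-a\nabla F\cdot\nabla\varphi\Big\}.
\]
Replace $b+\E$ by $-2\rho_0r^{-2}\omega$, and $a\nabla F\cdot\nabla\varphi$ by $\rho_0r^{-3}\nabla_\omega F\cdot\nabla_\omega\varphi$. By Lemma \ref{coef}, the error is at most
\[
C\theta(T)\int_0^{2T}\Big\{R^{-1}\big(\theta(s)+R^{-3}\big)+\big([f(s)]+R^{-1}\big)R^{-3/2}D_j(s)^{1/2}\Big\}\dd s .
\]
This is $o(\theta(T))$ by \eqref{prof} and \eqref{diss}.

Now let $G(s,x,w)=F(R^3s,x,Rw)/m(R)$, and write $\varphi$ in the same variables. The remaining integral, divided by $\theta(T)$, is
\[
\rho_0\int_0^{t/R^3}\!\!\iint|w|^{-3}\big(G\mathcal A\varphi-\nabla_\omega G\cdot\nabla_\omega\varphi\big).
\]
Take any sequence $T\to\infty$ and $t\in[T,2T]$. Along a subsequence, $t/R^3$ converges, so $\mathcal A\varphi$ and $\nabla_\omega\varphi$ converge strongly. By \eqref{diss}, $G$ and $\nabla_\omega G$ converge weakly in $L^2$. In the weak equation for $G$, the term $w\cdot\nabla_xG$ carries the factor $R^4$ and all other terms are bounded. The limit of $G$ therefore belongs to $\mathcal V$ for almost every $(s,|w|)$. By the definition of $\mathcal A$, the last integral tends to zero. This proves \eqref{dual}.

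\step4{Screening} The integrand in \eqref{Easym} is $O(\theta(T))$. If \eqref{Easym} fails, there are $\eta>0$ and $T_i\to\infty$ such that the integrand exceeds $\eta\nu_i$, where $\nu_i=\theta(T_i)$, on a subset of $[T_i,2T_i]$ of measure at least $\eta T_i$. Apply Chebyshev's inequality to \eqref{diss} and \eqref{slow}, discarding measure at most $2^{-j}\eta T_i$ for the index $j$. We can then choose $t_i$ in this subset so that, for every $j$,
\[
\limsup_{i\to\infty}R^3D_j(t_i)<\infty,\qquad \int_0^j\|F(t_i)-F(t_i-l)\|_j^2\dd l\to0 .
\]

Along a subsequence, $F(t_i,x,Rw)/m(R)$ converges weakly on $\{w\ne0\}$ to some $\hat G(x,w)$, with $\nabla_\omega\hat G$ locally in $L^2$. The functions $F(t_i-l,x,Rw)/m(R)$ of $(l,x,w)$ have the same weak limit. Test \eqref{VPL} on $[t_i-1,t_i]$ in these variables. The transport term carries the factor $R$ and the others are bounded, so $\hat G\in\mathcal V$ for almost every $|w|$. Any weak limit of $F^\flat(t_i,x,Rw)/m(R)$ takes values in $\overline{\mathcal V}$. By \eqref{dual} it equals $\hat G$.

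Let $\rho_*=\int\hat G\dd w$. The bound on $F^\flat$ gives $\rho[F^\flat(t_i)]/\nu_i\rightharpoonup\rho_*$ in $L^2(\Omega)$. By \eqref{gbound}, Lemma \ref{blow} applies to $h_i=g(t_i+\cdot)/\nu_i$; let $h$ be the limit. Again by \eqref{gbound}, the regions $j\le r\le R/j$ and $r\ge jR$ contribute at most $Cj^{-2}$ to $\rho[h_i]$, with $C$ independent of $j$. On $V_j$ the Maxwellian $M_\alpha$ is negligible. Hence $\rho[h_i]\rightharpoonup\rho[h]+\rho_*$, both in $(t,x)$ and at $t=0$.

By Lemma \ref{blow}(1), this limit is $-\Delta_x\mathcal D\rho_*$. By elliptic compactness, $\E(t_i)/\nu_i$ and $-\nabla_x\mathcal D\rho[F^\flat(t_i)]/\nu_i$ both converge in $L^2$ to $-\nabla_x\mathcal D\rho_*$. This contradicts the choice of $t_i$ and proves \eqref{Easym}.

\step5{The Alternative} In the first case $\rho[F^\flat]$ is constant in $x$, and the claim follows from \eqref{Easym}.

In the second case let $F_0=\mu+\e r^{-k}\psi_0(x,\omega)$ for $r\ge1$, with $0\le\psi_0\le1$. Correct $\mu$ by $O(\e)$ on $r<1$ to fix the mass, energy and angular momentum. The substitution $y=r^3/r_t^3$ in \eqref{flat} gives, up to an exponentially small error,
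\[
\rho[F^\flat(t)]=\frac\e3(6\rho_0t)^{1-k/3}\int_{\mathbb S^2}\mathcal B\psi_0\dd\omega,\qquad \mathcal B=\int_0^1y^{\mathcal A/6}(1-y)^{k/3-2}\dd y\ \Pi .
\]
The operator $\mathcal B$ is bounded, self-adjoint and injective on $\overline{\mathcal V}$, so its range is dense there. The admissible $\psi_0$ span a dense subspace of $L^2$. Hence $\int\mathcal B\psi_0\dd\omega$ is nonconstant for one of them, and \eqref{Easym} gives the rate $T^{-(k-3)/3}$.

Finally, if $0\ne U\in\mathcal K$, then $(U\cdot\omega)^2\in\mathcal V$. Its angular integral $\frac{4\pi}3|U|^2$ is not constant.\qed

\section{Gaussian Tails}\label{S:gauss}

We prove Theorem \ref{gauss}. Let $N(t)=\|f(t)\|_{\infty,6}$. By \eqref{decay} with $m=\e z^{-10}$, we have $N\ls\e(1+t)^{-4/3}$. With $\PP=\PP_F+8\pi\mu$,
\begin{equation}\label{Pf}
|\PP f|\ls N\vv^2\mu .
\end{equation}
Our barriers are functions of $t$ and $u=2+r^2+2\phi\ge1$; this is a pointwise form of Guo's weight $e^\phi$ \cite{G12}. They satisfy \eqref{spec}, and $(Y+\E\cdot\nabla)u=2\partial_t\phi=O(N)$.

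Let $W=e^{-\Sigma(t,u)}$, where $q=\partial_u\Sigma$ is positive and bounded and $|\partial_uq|\ls q/u$. We have $a:\nabla^2W=4(av\cdot v)W_{uu}+2(\tr a)W_u$. So Lemma \ref{coef} gives, for $r\ge1$,
\begin{equation}\label{WKB}
\frac{\PP W}W=-\partial_t\Sigma+\frac{4\rho_0}{\sqrt u}\,q\big(1-q+O(u^{-1/2})\big)+O(N).
\end{equation}
We write $W^\pm=W\exp(\pm C\int_0^tN)$, with $C$ so large that the last term acquires the sign $\pm$. Note that $W^\pm\simeq W$.

\subsection{Decay in the Gaussian-Weighted Norms}
Let $k=\vartheta_0-\vartheta$ and $W=e^{-u/2}u^{-\vartheta/2}\big(\sqrt u+t/(1+k)\big)^{-k}$. By \eqref{WKB}, $\PP W^+\ge u^{-1/2}W^+$ for large $r$. Theorem \ref{main} with $K=3\vartheta_0+10$ and $m=C\e z^{-K}$ gives $N\ls\e(1+t)^{-k}$. By \eqref{Pf} and Lemma \ref{comp}, $|f|\ls\e W$. This is the upper bound in (1).

For the lower bound let $w_j=e^{-u/2}u^{-j/2}$ and $j=\vartheta_0$. For large $r$, \eqref{WKB} gives $\PP w_j^-\le C_1w_{j+1}^+$ and $\PP w_{j+1}^+\ge0$. Thus $w_j^--C_1tw_{j+1}^+$ is a subsolution there. A multiple of the supersolution $(e^{-3u/4})^+$ absorbs \eqref{Pf} and dominates on bounded velocities. Hence
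\[
f\ge c'(w_j^--C_1tw_{j+1}^+)-C\mu^{3/4}.
\]
At $r=C_2t$, with $C_2$ and $t$ large, this gives $\mu^{-1/2}\vv^\vartheta f\ge c''t^{\vartheta-\vartheta_0}$.

\subsection{The Sharp Stretched-Exponential Rate}

\begin{lemma}[Hamilton--Jacobi Solution]\label{HJ}
Let $0<\kappa<1$. There is a smooth function $\mathsf S_\kappa(\tau,u)$ on $\{\tau\ge0,\ u>0\}$ such that, with $p=\partial_u\mathsf S_\kappa$,
\[
\partial_\tau\mathsf S_\kappa=\frac{2p(1-p)}{3\sqrt u},\qquad \mathsf S_\kappa(0,u)=\kappa u,\qquad \mathsf S_\kappa(\tau,0+)=I(\kappa)^{1/3}\tau^{2/3}.
\]
Moreover $0<p\le\kappa$, $0\le u\partial_up\le C_\kappa p$, and $p\to0$ as $\tau\to\infty$ for fixed $u$.
\end{lemma}

\begin{proof}
Let $X(p)=(I(\kappa)-I(p))p^{-3}(1-p)^{-3}$ on $(0,\kappa]$. Then $X'=-3\,\Xi\,p^{-4}(1-p)^{-4}$, where
\[
\Xi(p)=p^3(1-p)^3+(1-2p)(I(\kappa)-I(p)).
\]
Since $\Xi'=-2(I(\kappa)-I(p))\le0$, we have $\Xi\ge\Xi(\kappa)>0$. So $X(p)=\tau u^{-3/2}$ defines a smooth function $p(\tau,u)$. It has the stated properties, because $u\partial_up=-\frac32X/X'$.

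Put $L=\sqrt u/(p(1-p))$, so that $\tau=L^3(I(\kappa)-I(p))$, and define $\mathsf S_\kappa=\tau/L+pu$. Differentiating in the variables $(L,p)$ gives $\mathrm d\mathsf S_\kappa=p\dd u+\frac2{3L}\dd\tau$. The two boundary values correspond to $p=\kappa$ and $p\to0$.
\end{proof}

From here on, constants may depend on the solution and on the exponents.

\step1{A Supersolution} Let $\kappa'\in(0,1)$ and $c=\lambda^{2/3}c_{\kappa'}$ with $0<\lambda<1$. Take $\Sigma=\mathsf S_{\kappa'}(6\rho_0\lambda t,u)+\frac72\log u$. By \eqref{WKB}, for large $r$,
\[
\frac{\PP W^+}{W^+}\ge\frac{4\rho_0}{\sqrt u}\Big\{(1-\lambda)p(1-p)+\frac7{2u}-\frac C{\sqrt u}\Big(p+\frac1u\Big)\Big\}\ge u^{-3/2}.
\]
Lemma \ref{HJ} also gives $\mu^{\kappa'}\ls e^{ct^{2/3}}\vv^7W^+\ls1$. Fix any sufficiently large $r_0$, and suppose that on $[0,T]$ a function $w$ satisfies
\[
\PP w\le ne^{-ct^{2/3}}\vv^2\mu\ \ (r\ge r_0),\qquad w\le ne^{-ct^{2/3}}\ \ (r\le r_0),\qquad w(0)\le n\mu^{\kappa'}\vv^{-7}.
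\]
Then Lemma \ref{comp} gives, with a constant independent of $n$ and $T$,
\begin{equation}\label{gtail}
w\ls ne^{-ct^{2/3}}\vv^{-7}.
\end{equation}

\step2{Upper Bound} Let $0<c<c_\kappa$, and choose $\kappa'<\kappa$ with $c<c_{\kappa'}$. Put $n_c(T)=\sup_{t\le T}e^{ct^{2/3}}N(t)$. By \eqref{Pf}, estimate \eqref{gtail} applies to $\pm f$ with $n=C(1+n_c(T))$.

Suppose that $n_c$ is unbounded. Choose $t_i\to\infty$ with $e^{ct_i^{2/3}}N(t_i)\ge n_c(t_i)/2$, and let $\nu_i=N(t_i)$. For each $L$ and large $i$, we have $|g|\ls\nu_i\vv^{-7}$ on $[t_i-L,t_i]$. Lemma \ref{blow}(2) and interpolation give $\|g(t_i)\|_{\infty,6}=o(\nu_i)$. Since $\mathcal E=\mathcal E_\mu$, Lemma \ref{mod} gives $|\alpha|\ls\|g\|_{\infty,6}$. So $N(t_i)=o(\nu_i)$, a contradiction. Hence
\begin{equation}\label{up}
\|f(t)\|_{\infty,7}\ls e^{-ct^{2/3}}\qquad\text{for every }c<c_\kappa .
\end{equation}

\step3{Lower Bound} Fix $\kappa'\in(\kappa,1)$ and $c\in(c_\kappa,c_{\kappa'})$. Given $\tilde c\in(c_\kappa,c)$, write $\tilde c=\lambda^{2/3}c_{\tilde\kappa}$ with $\tilde\kappa>\kappa$ and $\lambda>1$. Take $\Sigma=\mathsf S_{\tilde\kappa}(6\rho_0\lambda t,u)$.

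By \eqref{WKB}, $\PP W^-\le0$ for large $r$. Also $W^-\le e^{-\tilde ct^{2/3}}$, and $W^-(0)\le f_0$ for large $r$. So \eqref{gtail} applies to $w=W^--f$ and gives
\[
W^-(T)-N(T)\ls\vv^{-7}\big(e^{-\tilde cT^{2/3}}+n_c(T)e^{-cT^{2/3}}\big).
\]
Since $p\to0$, for each fixed $v$ the quantity $e^{\tilde cT^{2/3}}W^-(T)$ tends to a positive limit that does not depend on $v$. Fix $v$ so large that the first term on the right is absorbed. We obtain
\begin{equation}\label{nlow}
n_c(T)\gtrsim e^{(c-\tilde c)T^{2/3}}\qquad\text{for large }T.
\end{equation}

Fix $\gamma\in(0,1)$, and take $\tilde c$ so close to $c_\kappa$ that $c-\tilde c>\gamma^{2/3}(c-c_\kappa)$. By \eqref{up}, the times $t\le\gamma T$ cannot account for \eqref{nlow}. Hence $\sup_{[\gamma T,T]}N\gtrsim e^{-\tilde cT^{2/3}}$.

Restart Theorem \ref{main} at time $\gamma T$ with a multiple of $z^{-6}$. By uniqueness and \eqref{stab}, $\sup_{t\ge\gamma T}N\ls N(\gamma T)$. Letting $\tilde c\to c_\kappa$ and then $\gamma\to1$, we find $N(t)\ge\exp\{-(c_\kappa+o(1))t^{2/3}\}$. Finally, $N\le\|f\|_\infty^{1/7}\|f\|_{\infty,7}^{6/7}$ and \eqref{up} give the same lower bound for $\|f\|_\infty$.\qed

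\end{document}
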